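\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thmtool}[lemma]{Theorem}
\newtheorem{defi}[lemma]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Edge disjoint Hamilton cycles in random subgraph processes on arbitrary base graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h(G)$ be the maximum number of edge disjoint Hamilton cycles in $G$, and let $h^*(G)$ be its fractional relaxation. We show that there is an absolute constant $c>0$ such that for \emph{every} graph or digraph $G$ on $n$ vertices, with $n$ large:
\begin{enumerate}
\item For every $p$, with high probability the random subgraph $G_p$ satisfies $|h(G_p)-p\cdot h(G)|\le (np)^{1-c}\log n$;
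\item $h^*(G)-h(G)\le n^{1-c}$.
\end{enumerate}
Consequently, in the random subgraph process on $G$ the hitting time of $k$ edge disjoint Hamilton cycles is with high probability $(1+o(1))\,k\cdot e(G)/h(G)$, whenever $(n\log n/h(G))^{2/c}\le k\le h(G)$. No assumption is made on the degrees or the expansion of $G$. We also construct digraphs with $n^{2/3-o(1)}$ edge disjoint Hamilton cycles for which $G_{1/2}$ is with high probability not Hamiltonian. So a polynomial error term is unavoidable in the first statement.
\end{abstract}

\section{Introduction}

Reveal the edges of $K_n$ one at a time in a uniformly random order. The \emph{hitting time} of an increasing property is the number of edges revealed when the property first holds. Ajtai, Koml\'os and Szemer\'edi \cite{AKS} and Bollob\'as \cite{B} proved that with high probability a Hamilton cycle appears as soon as the minimum degree is 2. Bollob\'as and Frieze \cite{BF} proved the same for $k$ edge disjoint Hamilton cycles and minimum degree $2k$, for every fixed $k$.

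\subsection*{The random subgraph process}

Replacing $K_n$ by a \emph{base graph} $G$ gives the \emph{random subgraph process} on $G$. We write $\tau_{\mathcal H_k}$ for the hitting time of containing $k$ edge disjoint Hamilton cycles. We write $G_p$ for the subgraph keeping each edge of $G$ independently with probability $p$.

Johansson \cite{J} proved the hitting time theorem for one cycle when $\delta(G)\ge(\frac12+\eps)n$. Alon and Krivelevich \cite{AK} proved it for every fixed $k$, for these graphs and for two classes of dense pseudo--random graphs. It is now also known for the hypercube \cite{CEGKO}, and Chen, Chen, Im and Wang \cite{CCIW} proved it for $(n,d,\lambda)$--graphs with $d/\lambda$ large and $k$ up to a small multiple of $\min\{d,\log n\}$. On the level of thresholds, Krivelevich, Lee and Sudakov \cite{KLS} treated all Dirac graphs. Brada\v{c} and Janzer \cite{BJ} showed that if $G$ is a connected Cayley graph of degree $d$, then $G_p$ is with high probability Hamiltonian once $pd\ge(n\log n/d)^C$.

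Each of these results starts from a structural reason for $G$ to be Hamiltonian, and shows that this reason survives in a random subgraph. In this paper we ask what can be said about an arbitrary base graph. The minimum degree no longer determines the answer. For example, take two cliques of order $n/2$ joined by a matching of size $n/10$. For $\log n\ll k\le n/20$, it takes five times longer to collect $2k$ matching edges than to reach minimum degree $2k$. Nor can one expect a simple list of obstructions, as Hamiltonicity is NP--complete.

\subsection*{Arbitrary base graphs}

For a graph or digraph $G$, let $h(G)$ be the maximum number of edge disjoint Hamilton cycles in $G$. Digraphs have no loops or parallel arcs, and cycles in them are directed. Our main result is that this one parameter governs the process.

\begin{thm}\label{thmMain}
There is an absolute constant $c>0$ such that for every graph or digraph $G$ on $n$ vertices and every $0<p\le1$, with high probability
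$$|h(G_p)-p\cdot h(G)|\le (np)^{1-c}\log n .$$
\end{thm}

\begin{corol}\label{corHit}
Let $G$ be a Hamiltonian graph or digraph on $n$ vertices, and suppose that $(n\log n/h(G))^{2/c}\le k\le h(G)$. Then with high probability
$$\tau_{\mathcal H_k}=(1+o(1))\,\frac{k\cdot e(G)}{h(G)} .$$
\end{corol}

The corresponding statement for edge disjoint spanning trees is due to Karger \cite{K}, and rests on the min--max theorem for packing bases of a matroid. No such theorem is available for Hamilton cycles.

Theorem \ref{thmMain} transfers any packing theorem for dense or moderately dense graphs to random subgraphs. For instance, let $np\ge\log^Cn$ with $C$ a large constant. Combined with \cite{CKLOT}, it gives $(\frac18-o(1))np$ edge disjoint Hamilton cycles in $G_p$ for every Dirac graph $G$. Combined with \cite{KO}, it gives $(\frac12-o(1))np$ for every regular tournament. It also shows that the condition $pd\ge(n\log n/d)^C$ of \cite{BJ} suffices for the Hamiltonicity of $G_p$ whenever $h(G)\ge d$. This covers every graph that stays Hamiltonian after the deletion of any subgraph of maximum degree at most $2d$.

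\subsection*{Fractional packings}

Let $h^*(G)$ be the maximum total weight of a non--negative weighting of the Hamilton cycles of $G$ in which the cycles through each edge have weight at most 1. Haxell and R\"odl \cite{HR} proved that the integer and fractional packing numbers of a \emph{fixed} graph differ by $o(n^2)$. We prove an analogue for Hamilton cycles, with a power saving.

\begin{thm}\label{thmFrac}
There is an absolute constant $c>0$ such that every graph or digraph $G$ on $n$ vertices, with $n$ sufficiently large, satisfies $h^*(G)-h(G)\le n^{1-c}$.
\end{thm}

Asymptotically optimal Hamilton packings were previously obtained under assumptions of pseudo--randomness, expansion or large minimum degree; see e.g.\ \cite{FK,FKS,FKL,KO,DKLMPS}. As an example of Theorem \ref{thmFrac}, averaging one cycle over the automorphism group shows that a Hamiltonian edge--transitive graph has $h^*(G)=e(G)/n$. Hence all but $n^{2-c}$ of its edges can be decomposed into Hamilton cycles.

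\subsection*{Sparse packings}

Theorem \ref{thmMain} is informative when $h(G)$ is larger than $n^{1-c}\log n$. A restriction of this form is necessary, and the theorem is false for every $c>1/3$.

\begin{thm}\label{thmExample}
For infinitely many $n$ there is a digraph $G$ on $n$ vertices with $h(G)=\Omega((n/\log n)^{2/3})$, such that with high probability $G_{1/2}$ is not Hamiltonian.
\end{thm}

Perfect matchings behave differently. By a theorem of Goel, Kapralov and Khanna \cite{GKK}, a random half of a $d$--regular bipartite graph has a perfect matching with high probability already when $d\ge C\sqrt{n\log n}$.

\subsection*{Paper structure}

Section \ref{sec-pre} collects the tools. Theorems \ref{thmMain} and \ref{thmFrac} and Corollary \ref{corHit} are proved in Section \ref{sec-main}, and Theorem \ref{thmExample} in Section \ref{sec-ex}. Section \ref{sec-rem} contains open problems.

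The proof draws a Hamilton cycle from an optimal fractional packing, and uses its edge probabilities to split the graph into expanding clusters. Of the cycle we remember only how many arcs it sends between clusters. We make these numbers almost deterministic without changing their means or losing connectivity, and then realize them in the random subgraph.

Several ingredients are adapted from earlier work. Partitions into expanding clusters were used for Hamiltonicity by K\"uhn, Lo, Osthus and Staden \cite{KLOS}. Partitioning the bipartite double of a digraph and merging cycles cluster by cluster follows Lo, Patel and Y{\i}ld{\i}z \cite{LPY}. Building paths from matchings between random layers is as in Ferber, Kronenberg and Long \cite{FKL}. The exchange in Lemma \ref{lemPattern} is modelled on equitable edge colouring \cite{dW}. Spread measures were obtained from random partitions in \cite{JLS,KMP}.

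\section{Preliminaries}\label{sec-pre}

Logarithms are natural, $n$ is assumed to be large, and we omit inessential rounding. An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $n^{-\omega(1)}$. We use the following terminology.
\begin{itemize}
\item Each vertex $v$ has two \emph{slots}, an out--slot $v^+$ and an in--slot $v^-$. The arc $uv$ covers $u^+$ and $v^-$. In this way digraphs are bipartite graphs on the slots.
\item A \emph{forest} is a spanning union of vertex disjoint directed paths, where single vertices count as paths. The slots it does not cover are \emph{free}.
\item Two digraphs are \emph{pair disjoint} if no unordered pair of vertices carries an arc of both.
\item For arc weights $y$, we write $y(T)$ for the weight of a set $T$ of arcs, and $y(U,U')$ for the weight between two sets of slots.
\item $\Gamma(y)$ is the random multidigraph in which the multiplicities of the arcs $e$ are independent Poisson variables with means $y(e)$. The union of independent copies of $\Gamma(y)$ and $\Gamma(y')$ is distributed as $\Gamma(y+y')$.
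\end{itemize}

\subsection*{Probabilistic bounds}

\begin{lemma}[see e.g.\ \cite{H,JLR}]
The following inequalities hold.
\begin{itemize}
\item (Chernoff) If $X$ is Poisson or a sum of independent $[0,1]$--valued variables, and $\E X\le\mu$, then $\Pr(|X-\E X|\ge a\mu)\le2e^{-a^2\mu/3}$ for $0<a\le1$.
\item (McDiarmid) If $X$ is a function of independent variables, the $i$th of which affects it by at most $c_i$, then $\Pr(|X-\E X|\ge a)\le2\exp(-2a^2/\sum c_i^2)$.
\item (Hoeffding) If $X$ is the average of a $[0,M]$--valued function over a uniformly random set of size $b$, then $\Pr(|X-\E X|\ge a)\le2\exp(-2a^2b/M^2)$.
\end{itemize}
\end{lemma}

A random set $H$ is \emph{$q$--spread} if $\Pr(J\subseteq H)\le q^{|J|}$ for every set $J$.

\begin{thmtool}[Frankston, Kahn, Narayanan and Park \cite{FKNP}]\label{thmFKNP}
There is an absolute constant $C_0$ with the following property. Let $H$ be a $q$--spread random subset of size $m\ge2$ of a finite set. Keep each element of the ground set independently with probability at least $C_0q\log m$. Then with probability at least $1/2$ the kept set contains a member of the support of $H$.
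\end{thmtool}

\subsection*{Singular values}

Let $\sigma_1(Z)\ge\sigma_2(Z)\ge\dots$ be the singular values of a matrix $Z$. A \emph{line} is a row or a column. We use four standard facts.
\begin{itemize}
\item If $Z\ge0$, then $\sigma_1(Z)$ is at most the largest line sum.
\item $|\sigma_2(Z)-\sigma_2(Z')|\le\sigma_1(Z-Z')$.
\item (Ky Fan) For orthonormal $f_1,f_2$ and orthonormal $g_1,g_2$ we have $f_1^TZg_1+f_2^TZg_2\le\sigma_1(Z)+\sigma_2(Z)$.
\item (Cheeger) If a weighted bipartite graph $y$ with degrees $d_v$ has conductance at least $\alpha$, then the matrix $(y(uv)/\sqrt{d_ud_v})$ has $\sigma_2\le1-\alpha^2/2$.
\end{itemize}

\begin{defi}
A \emph{$(\Lambda,\xi)$--kernel of order $m$} is an $m\times m$ matrix $Z$ with entries in $[0,\Lambda/m]$, all line sums in $[1-\xi,1+\xi]$, and $\sigma_2(Z)\le1-1/\Lambda$.
\end{defi}

\begin{lemma}\label{lemSample}
Let $Y$ be a matrix with at most $n$ rows, and let $a_u,b_v\ge0$ be weights on its rows and columns with $\sum_vb_v\le2n$. Suppose that for all rows $u,u'$ and columns $v,v'$
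$$\Big|\sum_v(b_v-1)Y_{uv}Y_{u'v}\Big|\le\frac\xi n,\qquad\Big|\sum_u(a_u-1)Y_{uv}Y_{uv'}\Big|\le\frac\xi n .$$
Then $Z=(\sqrt{a_ub_v}\,Y_{uv})$ satisfies $\sigma_2(Z)^2\le\sigma_2(Y)^2+3\xi$.
\end{lemma}

\begin{proof}
Let $Y'=(\sqrt{b_v}\,Y_{uv})$. The entries of $Z^TZ-Y'^TY'$ are at most $\sqrt{b_vb_{v'}}\,\xi/n$ in absolute value, so its Frobenius norm is at most $2\xi$. Similarly, $Y'Y'^T-YY^T$ has Frobenius norm at most $\xi$. Hence $\sigma_2(Z)^2\le\sigma_2(Y')^2+2\xi\le\sigma_2(Y)^2+3\xi$.
\end{proof}

\subsection*{Graph theory}

A digraph on $m$ vertices is a \emph{robust $(\nu,\mu)$--outexpander} if for every set $X$ with $\mu m\le|X|\le(1-\mu)m$, at least $|X|+\nu m$ vertices have at least $\nu m$ in--neighbours in $X$.

\begin{thmtool}[Lo and Patel \cite{LP}]\label{thmLP}
Let $4(\log^2m/m)^{1/13}<\nu\le\mu\le\gamma/16<1/16$. Every robust $(\nu,\mu)$--outexpander on $m$ vertices with all in-- and out--degrees at least $\gamma m$ is Hamiltonian.
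\end{thmtool}

A \emph{splitting} of a forest $F$ is a partition of its free out--slots into sets $A'_1,\dots,A'_r$ and of its free in--slots into sets $B'_1,\dots,B'_r$, with $|A'_i|=|B'_i|>0$. Join $i$ and $j$ if some path of $F$ has its free slots in $B'_i$ and $A'_j$. The splitting is \emph{connected} if the resulting graph on $[r]$ is connected.

\begin{lemma}\label{lemMerge}
Let $F$ be a forest with a connected splitting. Let $D_1,\dots,D_r$ be independent random sets of arcs, with $D_i\subseteq A'_i\times B'_i$. Suppose that for every $i$ and every bijection between $A'_i$ and $B'_i$, identifying the two sets along the bijection turns $D_i$ into a Hamiltonian digraph with probability at least $1-\kappa$. Then with probability at least $1-r\kappa$, the forest $F$ can be extended to a Hamilton cycle by arcs of $\bigcup D_i$.
\end{lemma}

\begin{proof}
Extend $F$ to a permutation of the vertices by an arbitrary temporary perfect matching between $A'_i$ and $B'_i$ for each $i$. For $i=1,\dots,r$ in turn, delete the $i$th temporary matching. The cycles that met it break into paths, and these paths define a bijection between $B'_i$ and $A'_i$ which is independent of $D_i$. With probability at least $1-\kappa$, arcs of $D_i$ join all these paths into a single cycle.

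Each step only merges vertex sets of cycles. So at the end, for each $i$, the vertices with a slot in $A'_i\cup B'_i$ lie on a common cycle. Every path of $F$ lies within one cycle and the splitting is connected, so there is only one cycle.
\end{proof}

\section{Arbitrary base graphs}\label{sec-main}

Throughout this section $L\ge\log n$ is a parameter, and
$$\eps=\frac1L,\quad\Lambda=L^4,\quad\rho=L^{-1000},\quad\delta=\rho^{10},\quad\eta=\delta^{10},\quad\theta=\eta^{10},\quad\zeta=\theta^{10}.$$
Let $\ell$ be a prime between $\zeta^{-10}$ and $2\zeta^{-10}$, and put $s=\lceil\eta^{-2}\rceil$ and $K=s\ell$. We assume that $n\ge\ell^{20}$. All these quantities are bounded powers of $L$, and implicit constants are absolute.

We fix a random directed Hamilton cycle $H$ on a set of $n$ vertices, such that
$$x(e):=\Pr(e\in H)\le L/n\quad\text{for every arc }e.$$
Every slot has weighted degree 1 under $x$.

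\begin{defi}
A forest is \emph{completable} if it has a connected splitting with $r\le4L$, such that for every $i$ there is a $(\Lambda,\Lambda^{-6})$--kernel $Z_i$ on $A'_i\times B'_i$, of order at least $\rho n/\Lambda$, with $Z_i\le\Lambda x/\rho$ entrywise.
\end{defi}

The proof rests on two main lemmas.

\begin{lemma}\label{lemma1}
Using additional randomness, one can find in $\Gamma((1+3\eps)Kx)$ a family $\mathcal F$ of at most $K$ pair disjoint completable forests with $\E|\mathcal F|\ge(1-O(\eps))K$, such that any out--slot and any in--slot are simultaneously free in at most $2\rho^2K$ of the forests.
\end{lemma}

\begin{lemma}\label{lemma2}
Let $F$ be a completable forest, and let $Q$ be a graph of maximum degree at most $2K$. Let $y=\eps x/(2\rho^2)$ on arcs between free slots of $F$, and $y=0$ elsewhere. With probability at least $1-\eps$, the forest $F$ can be extended to a Hamilton cycle by arcs of $\Gamma(y)$ that do not lie on edges of $Q$.
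\end{lemma}

We first deduce the results from these lemmas.

\begin{proof}[Proof of Theorems \ref{thmMain} and \ref{thmFrac}]
Take the family $\mathcal F$ of Lemma \ref{lemma1}. The weights $y$ of its members sum to at most $\eps Kx$, so an independent copy of $\Gamma(\eps Kx)$ supplies each member with its own independent $\Gamma(y)$. Apply Lemma \ref{lemma2} to the forests in turn, with $Q$ consisting of the pairs used by all the forests and by the cycles completed so far. It follows that $\Gamma((1+4\eps)Kx)$ contains, in expectation, $(1-O(\eps))K$ pair disjoint Hamilton cycles.

Now let $G$ be a graph or digraph, and write $h^*=h^*(G)\le n$. Let $C$ be a large absolute constant, and suppose first that $L:=(np)^{1/C}\ge\log n$. Then $n\ge\ell^{20}$. We claim that
\begin{equation}\label{eqLower}
\E\,h(G_p)\ge ph^*-O(np/L).
\end{equation}
This is trivial if $h^*<n/L$. Otherwise, draw $H$ with probabilities proportional to an optimal fractional packing, orienting each cycle arbitrarily if $G$ is undirected. Every edge of $G$ is used with probability at most $1/h^*\le L/n$. So the edges of $G$ that appear in $\Gamma((1+4\eps)Kx)$ do so independently, each with probability at most $p_0=(1+4\eps)K/h^*$. We have $p/p_0\ge np/(2KL)\ge L$, and $G_p$ contains $\lfloor p/p_0\rfloor$ edge disjoint subgraphs distributed as $G_{p_0}$. Hence $\E\,h(G_p)\ge\lfloor p/p_0\rfloor(1-O(\eps))K$, which gives \eqref{eqLower}.

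By linear programming duality, there are edge weights $f(e)\in[0,1]$ of total $h^*$ under which every Hamilton cycle of $G$ has weight at least 1. Thus $h(G_p)\le f(G_p)$, where $f(G_p)$ has mean $ph^*$ and variance at most $np$. Together with \eqref{eqLower} this yields
\begin{equation}\label{eqMean}
\E\,|h(G_p)-ph^*|\le\E\,[f(G_p)-h(G_p)]+\sqrt{np}=O\big((np)^{1-1/C}\big).
\end{equation}
Put $c=1/(2C)$. The case $p=1$ of \eqref{eqMean} gives Theorem \ref{thmFrac}.

If instead $(np)^{1/C}<\log n$, then the left side of \eqref{eqMean} is at most $2np\le2(np)^{1-c}\sqrt{\log n}$. In both cases it is $o((np)^{1-c}\log n)$. Also $p(h^*-h(G))\le pn^{1-c}\le(np)^{1-c}$. Theorem \ref{thmMain} now follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corHit}]
Write $h=h(G)$, fix $0<a<1$, and let $p_\pm=(1\pm a)k/h$. For $p\le2k/h$ the error in Theorem \ref{thmMain} is at most $2(n/h)k^{1-c}\log n\le2k/\log n$. So with high probability $h(G_{p_-})<k$, and $h(G_{p_+})\ge k$ if $p_+\le1$. Generate the process by giving the edges independent uniform labels in $[0,1]$. Then $G_p$ is the graph of the process at time $e(G_p)$, which is $(1+o(1))p\,e(G)$ with high probability for these values of $p$. If $p_+>1$, then $\tau_{\mathcal H_k}\le e(G)\le p_+e(G)$, as $k\le h$. Since $a$ is arbitrary, the corollary follows.
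\end{proof}

\subsection{Proof of Lemma \ref{lemma1}}

\subsubsection*{Clusters and types}

Partition the $2n$ slots into \emph{clusters} $W_1,\dots,W_r$ so as to minimize
$$\sum_{i<j}x(W_i,W_j)+\frac1{8n}\sum_i|W_i|^2 .$$
Neither splitting a cluster nor merging two clusters decreases this quantity. Therefore
$$x(U,W_i\setminus U)\ge\frac{|U||W_i\setminus U|}{4n}\quad(U\subseteq W_i),\qquad x(W_i,W_j)\le\frac{|W_i||W_j|}{4n}\quad(i\ne j).$$
By the second inequality, the weight leaving $W_i$ is at most $|W_i|/2$. So some slot of $W_i$ has weight at least $1/2$ inside $W_i$. This gives $|W_i|\ge n/(2L)$ and $r\le4L$.

Next we choose a set $S$ of \emph{special} vertices. The other vertices and their slots are \emph{ordinary}. Let $A_i$ and $B_i$ be the sets of ordinary out--slots and in--slots in $W_i$. The \emph{class} $(i,j)$ is the set of ordinary vertices $v$ with $v^-\in B_i$ and $v^+\in A_j$. Start with $S=\emptyset$, and apply the following rules for as long as possible, updating all sets after each application.
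\begin{itemize}
\item If $i\ne j$, $x(A_i,B_j)\ge\zeta$, and the arcs of $A_i\times B_j$ meeting a vertex $v$ have weight more than $\theta\,x(A_i,B_j)$, add $v$ to $S$.
\item If a non--empty class has fewer than $1/\theta$ vertices, add them all to $S$.
\end{itemize}
The first rule multiplies $x(A_i,B_j)$ by at most $1-\theta$, so it is used at most $3L/\theta$ times for each $(i,j)$. Hence $|S|\le4r^2L/\theta\le\theta^{-2}$.

Put $\alpha=1/(20L)$. If $U$ consists of at most half of the slots of $A_i\cup B_i$, then
\begin{equation}\label{eqCut}
x\big(U,(A_i\cup B_i)\setminus U\big)\ge\frac{|U|}{16L}-\frac{|U||S|L}{n}\ge\alpha|U| .
\end{equation}
For $v\in A_i\cup B_i$, let $d_v$ be its weighted degree in $A_i\times B_i$. By \eqref{eqCut} we have $\alpha\le d_v\le1$. By Cheeger's inequality,
\begin{equation}\label{eqGap}
Y_i:=\Big(\frac{x(uv)}{\sqrt{d_ud_v}}\Big)_{u\in A_i,\,v\in B_i}\quad\text{satisfies}\quad\sigma_2(Y_i)\le1-\alpha^2/2 .
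\end{equation}

The \emph{groups} are the sets $A_i$, the sets $B_i$, and the singletons consisting of one special slot. A \emph{type} $T$ is the set of arcs from one group of out--slots to one group of in--slots, and $w_T=x(T)$. There are at most $\theta^{-5}$ types. The types $A_i\times B_i$ are \emph{internal}, and the rest are \emph{crossing}. A type is \emph{special} if it involves a special slot. A crossing type is
$$\text{\emph{negligible} if }w_T<\zeta,\qquad\text{\emph{light} if }\zeta\le w_T<s,\qquad\text{\emph{heavy} if }w_T\ge s .$$
Special types are never heavy, and types between two special slots are negligible. By the first rule, and since $L/n\le\theta\zeta$,
\begin{equation}\label{eqShare}
\text{in a light or heavy type $T$, the arcs at any ordinary vertex have weight at most }\theta w_T .
\end{equation}
Arcs of internal or heavy types are \emph{bulk} arcs. The other arcs at an ordinary slot have total weight at most $r(\theta s+\zeta)+|S|L/n\le\eta$.

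\subsubsection*{Patterns}

A \emph{pattern} is a matrix $N=(N_T)$ of non--negative integers, indexed by the types, in which the line corresponding to each group sums to the size of that group. For example, $N(H)=(|H\cap T|)_T$ is a pattern with mean $(w_T)$. Given a pattern $N$, join $i,j\in[r]$ if one of the following holds:
\begin{enumerate}
\item[(a)] the class $(i,j)$ is non--empty;
\item[(b)] $N$ is positive on $A_i\times B_j$;
\item[(c)] for some $z\in S$, the pattern $N$ is positive on both $A_i\times\{z^-\}$ and $\{z^+\}\times B_j$.
\end{enumerate}
Call $N$ \emph{good} if this graph is connected and $N$ vanishes on all negligible types.

The entries of $N(H)$ may fluctuate by amounts linear in $n$. The next lemma removes the fluctuations. It is essential that its bound does not depend on $|S|$.

\begin{lemma}\label{lemPattern}
There is a random pattern $N$, good with probability at least $1-\eps$, such that $\E N_T=w_T$ and $|N_T-w_T|\le4r$ for every type $T$.
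\end{lemma}

\begin{proof}
With probability at least $1-|S|^2L/n$, the cycle $H$ has no arc inside $S$. In that case, walking along $H$ shows that the graph of $N(H)$ is connected. A spanning tree of this graph gives a set $\mathcal K$ of at most $2r$ types, on which $N(H)$ is positive, such that every pattern positive on $\mathcal K$ has a connected graph. In the remaining case let $\mathcal K=\emptyset$.

Consider all joint distributions of $\mathcal K$ and a pattern $N$ in which $\mathcal K$ has the above distribution, $N$ is positive on $\mathcal K$, and $\E N_T=w_T$ for all $T$. They form a non--empty compact set. Choose one that minimizes $\E\sum_TN_T^2$.

Suppose that two outcomes $(\mathcal K,N)$ and $(\mathcal K',N')$ have $|N_T-N'_T|>4r$ for some $T$. The integer matrix $N-N'$ has zero line sums. It is therefore a sum of matrices, each alternating between $1$ and $-1$ around a cycle of entries and agreeing in sign with $N-N'$. More than $4r$ of these cycles pass through $T$. At most $4r$ of them pass through a type of $\mathcal K\cup\mathcal K'$ at which $N$ and $N'$ differ by exactly 1. So some cycle $X$ passes through $T$ and through no such type.

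Then $N-X$ and $N'+X$ are patterns, positive on $\mathcal K$ and $\mathcal K'$ respectively. They have the same sum as $N$ and $N'$, and a strictly smaller total sum of squares. Moving an equal small probability from each old outcome to the corresponding new one contradicts minimality.

Thus any two values of $N_T$ differ by at most $4r$, and so $|N_T-w_T|\le4r$. Finally, by Markov's inequality, $N$ is positive on some negligible type with probability at most $\theta^{-5}\zeta\le\eps/2$.
\end{proof}

\subsubsection*{Layers}

We partition the ordinary vertices into \emph{layers} $V_a$, $a\in\mathbb Z_\ell$. An arc from $V_a$ to $V_{a+t}$ has \emph{step} $t$. For a heavy type $T$, let $m_{a,t}(T)$ be $\ell$ times the weight of the arcs of $T$ from $V_a$ to $V_{a+t}$. Call a step $t\ne0$ \emph{good} if $\sum_am_{a,t}(T)^2\le\eta^4w_T^2$ for every heavy $T$.

\begin{lemma}
There is a partition into layers with the following properties.
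\begin{itemize}
\item[(P1)] Every layer has at most $2n/\ell$ vertices. At every ordinary slot, a $(1\pm\eta)/\ell$ fraction of the bulk weight, and a $(1\pm\eta)/\ell$ fraction of the internal weight, goes to each layer.
\item[(P2)] In every light or heavy non--special type $T$, the arcs of each step have weight $(1\pm\eta)w_T/\ell$.
\item[(P3)] In every light or heavy type $T$, the arcs with an end in a given layer have weight at most $\sqrt\theta\,w_T$. Every layer contains at most a $\sqrt\theta$ fraction of each class.
\item[(P4)] All but at most $\eps\ell$ of the non--zero steps are good.
\end{itemize}
\end{lemma}

\begin{proof}
Assign the vertices to layers independently and uniformly. Since $x\le L/n$, (P1) holds w.v.h.p.\ by Chernoff's bound. So does (P3), by \eqref{eqShare} and because non--empty classes have at least $1/\theta$ vertices.

The steps of two arcs on different pairs of vertices are independent. So the weight in (P2) has variance at most $2w_TL/n$, and by Chebyshev's inequality (P2) fails with probability at most $r^2\ell\cdot2L\ell^2/(\eta^2\zeta n)=o(1)$.

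For (P4), fix $t\ne0$. Two arcs both go from $V_a$ to $V_{a+t}$, for a common $a$, with probability $\ell^{-3}$ if they are disjoint. This probability is $\ell^{-2}$ if they share just their tail or just their head, $\ell^{-1}$ if they are equal, and $0$ otherwise. By \eqref{eqShare},
$$\E\sum_am_{a,t}(T)^2\le w_T^2/\ell+2\theta w_T^2+\ell w_TL/n\le4\theta w_T^2 .$$
So $t$ fails to be good with probability at most $4r^2\theta/\eta^4=o(\eps)$, and (P4) holds with high probability.
\end{proof}

Fix such a partition.

\subsubsection*{The random arcs}

A \emph{block} is a pair $(t,a)$ with $1\le t\le\ell-1$ and $a\in\mathbb Z_\ell\setminus\{t\}$. It consists of the out--slots of $V_a$, the in--slots of $V_{a+t}$, and the bulk arcs between them. Since $\ell$ is prime, the blocks of step $t$ arrange the layers in a path $V_{2t},V_{3t},\dots,V_t$. They contain all ordinary slots except the out--slots of $V_t$ and the in--slots of $V_{2t}$. Each slot is left out for at most one value of $t$.

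We generate the following objects independently.
\begin{itemize}
\item $\Gamma_0$, a copy of $\Gamma((1-\delta)Kx)$ restricted to the arcs of the blocks.
\item For each $j\in[s]$ and each light or heavy type $T$, a \emph{pool} $P_{j,T}$, which is a copy of $\Gamma(\lambda_T\ell x)$ restricted to $T$. Here $\lambda_T=1+3\eps$ if $T$ is light, and $\lambda_T=3\eps$ if $T$ is heavy.
\item For each $1\le t\le\ell-1$ and $j\in[s]$, a pattern $N^{t,j}$ distributed as in Lemma \ref{lemPattern}.
\end{itemize}
The total intensity is at most $(1+3\eps)Kx$, as required.

A pool arc is \emph{spoiled} if another pool arc lies on the same pair of vertices, or if it shares an ordinary vertex with another pool arc of special type. An arc of $\Gamma_0$ of step $t$ is \emph{spoiled} if its pair carries a pool arc, or another arc of $\Gamma_0$ of step at most $t$. Unspoiled arcs lie on distinct pairs. Whether a pool arc, or an arc of $\Gamma_0$ of step less than $t$, is spoiled does not depend on the blocks of step $t$.

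\begin{lemma}
With probability at least $1-\eps$ the following hold, where in (Q2)--(Q4) we let $j\in[s]$ and $T$ range over the light and heavy types.
\begin{itemize}
\item[(Q1)] Every type $T$ has at most $\eta w_T$ spoiled arcs, and every vertex meets at most two spoiled arcs of $\Gamma_0$.
\item[(Q2)] $|P_{j,T}|\ge(\lambda_T-\eps/2)\ell w_T$, and every ordinary vertex meets at most $8\ell\min\{1,\theta w_T\}$ arcs of $P_{j,T}$.
\item[(Q3)] At most $4\sqrt\theta\,\ell w_T$ arcs of $P_{j,T}$ have an end in a given layer, and at most as many have a given step.
\item[(Q4)] If $T$ is light, then $\sum_tN^{t,j}_T\le(1+\eps)\ell w_T$.
\end{itemize}
\end{lemma}

\begin{proof}
Every arc has total intensity at most $2KL/n$. So an extra arc, added at any given position, would be spoiled with probability $O((|S|+1)KL/n)\le\ell^3/n$. As the multiplicities are Poisson, the expected number of spoiled arcs in $T$ is at most $2Kw_T\ell^3/n$. Markov's inequality and a union bound over the types give the first part of (Q1). A vertex that violates the second part lies in two pairs with two arcs each, or in one pair with three arcs. The probability that there is such a vertex is $O(K^4L^2/n)$.

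Properties (Q2) and (Q3) hold w.v.h.p.\ by Chernoff's bound, \eqref{eqShare}, (P2) and (P3). So does (Q4), since its summands are independent and at most $2s$.
\end{proof}

\subsubsection*{The matchings}

In each block, delete all arcs of $\Gamma_0$ at slots whose degree in the block exceeds $s$. By K\H{o}nig's theorem the remaining arcs split into $s$ matchings. Number these matchings by a uniformly random permutation of $[s]$. Let $M_{t,j}$ be the union of the $j$th matchings of the blocks of step $t$. It is a forest, since it follows a path of layers.

Mark each internal arc of $M_{t,j}$ independently with probability $\rho$. Call the slots covered by marked arcs \emph{marked}, and let $R_{t,j}$ be the set of vertices with both slots marked. Spoiled arcs have not been removed at this point, so the outcomes in different blocks are independent.

By (P1), the degree of a slot in a block is Poisson with mean at most $(1-\delta/2)s$. It is therefore at least $s$ with probability at most $4/(\delta^2s)\le\eta/2$. Hence every arc $e$ of a block of step $t$ satisfies
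\begin{equation}\label{eqArc}
\Pr(e\in M_{t,j})=(1\pm\eta)(1-\delta)\,\ell\,x(e).
\end{equation}
By (P1) again, every slot $v$ of such a block satisfies
\begin{equation}\label{eqSlot}
\Pr(v\text{ is not covered by }M_{t,j})\le2\delta,\qquad\Pr(v\text{ is marked})=(1\pm2\delta)\rho d_v .
\end{equation}
Put $\beta=\frac14(\rho\alpha/2)^4$.

\begin{lemma}\label{lemColour}
Fix $t$ and $j$, and write $M=M_{t,j}$ and $R=R_{t,j}$.
\begin{itemize}
\item[(R1)] If $t$ is good, then with probability at least $1-\eps$ every heavy type $T$ has $|M\cap T|=(1-\delta\pm\delta/4)w_T$.
\item[(R2)] W.v.h.p.\ at most $5\delta n$ ordinary slots are not covered by $M$.
\item[(R3)] Let $g$ be a fixed function on some $A_i$ or $B_i$, with values in $[0,\Lambda^2/n]$. Then w.v.h.p.
$$\Big|\sum_{v\text{ marked}}\frac{g(v)}{\rho d_v}-\sum_vg(v)\Big|\le3\delta\Lambda^2 .$$
\item[(R4)] Let $P$ be a fixed set of $\eps\ell w_T$ arcs of a light or heavy type $T$, obeying the bounds in (Q3). Then w.v.h.p.\ at least $\beta|P|$ of them have all their ordinary ends in $R$.
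\item[(R5)] W.v.h.p.\ $R$ meets every non--empty class.
\end{itemize}
\end{lemma}

\begin{proof}
(R1) Write $m_a=m_{a,t}(T)$. By (P2) we have $\sum_am_a=(1\pm\eta)w_T$, and the term $a=t$ is at most $\eta^2w_T$. So \eqref{eqArc} gives $\E|M\cap T|=(1-\delta\pm3\eta)w_T$. The number of arcs of $T$ in block $(t,a)$ is Poisson with mean at most $sm_a$, and $M$ takes a random one of $s$ disjoint sets of them. So the contribution of this block has second moment at most $(s^2m_a^2+sm_a)/s$. Hence
$$\mathrm{Var}\,|M\cap T|\le s\eta^4w_T^2+2w_T\le4\eta^2w_T^2 .$$
Now apply Chebyshev's inequality to each of the at most $r^2$ heavy types.

(R2), (R3) Each block has at most $4n/\ell$ slots, and at most $4n/\ell$ ordinary slots lie in no block of step $t$. Both statements follow from \eqref{eqSlot} and McDiarmid's inequality over the blocks. One block affects the sum in (R3) by at most $2\Lambda^2/(\rho\alpha\ell)$.

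(R4) Discard the arcs of $P$ that have step $0$ or $\pm t$, or that have an end in $V_t\cup V_{2t}$. At most $20\sqrt\theta\,\ell w_T\le|P|/2$ arcs are discarded. For each remaining arc, the slots of its ordinary ends lie in distinct blocks. So by \eqref{eqSlot} they are all marked with probability at least $4\beta$, and the expected count is at least $2\beta|P|$. Block $(t,a)$ affects the count by at most the number $c_a$ of arcs of $P$ meeting $V_a\cup V_{a+t}$. We have $c_a\le8\sqrt\theta|P|/\eps$ and $\sum c_a\le4|P|$, so McDiarmid's inequality applies.

(R5) This is the same argument, with the vertices of the class in place of $P$ and (P3) in place of (Q3).
\end{proof}

\subsubsection*{The forests}

Let $M'_{t,j}$ be obtained from $M_{t,j}$ by deleting all marked arcs and all spoiled arcs. The vertices of $R_{t,j}\cup S$ are isolated in it. For each light or heavy type $T$, define the \emph{demand}
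$$n_T=N^{t,j}_T-|M'_{t,j}\cap T| .$$
For light $T$ we have $n_T=N^{t,j}_T\le2s$. Call $(t,j)$ \emph{admissible} if $N^{t,j}$ is good and $1\le n_T\le2\delta w_T$ for every heavy $T$. For heavy $T$ we have $|N^{t,j}_T-w_T|\le4r\le\eta w_T$. So by (P4), (Q1), (R1) and Lemma \ref{lemPattern}, the expected number of admissible pairs is $(1-O(\eps))K$.

For each $j$ we go through $t=1,\dots,\ell-1$ in order. If $(t,j)$ is admissible, we form $F_{t,j}$ by adding to $M'_{t,j}$ exactly $n_T$ unused unspoiled arcs of $P_{j,T}$ for every light or heavy $T$. We require the ordinary ends of the added arcs to be distinct vertices of $R_{t,j}$. We also require one vertex of $R_{t,j}$ in every non--empty class to stay isolated. We show that w.v.h.p.\ this is possible whenever (Q1)--(Q4) hold.

Earlier steps have used at most $(1+\eps)\ell w_T$ arcs of a light pool, and at most $2\delta\ell w_T$ arcs of a heavy pool. So every pool still contains a set $P_T$ of $\eps\ell w_T$ unused unspoiled arcs. These sets can be chosen before the blocks of step $t$ are exposed. Hence by (R4), at least $\beta\eps\ell w_T$ arcs of $P_T$ have all their ordinary ends in $R_{t,j}$. Call these arcs \emph{candidates}. By (R5) we can set aside one vertex of $R_{t,j}$ in each non--empty class.

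Treat the non--special types greedily, in increasing order of weight. While we treat $T$, at most $2r^2(3s+2\delta w_T)$ vertices have been used or set aside. By (Q2), the number of candidates meeting them is at most
$$2r^2(3s+2\delta w_T)\cdot8\ell\min\{1,\theta w_T\}\le16r^2(3s\theta+2\delta)\ell w_T<\beta\eps\ell w_T .$$
So a further candidate is always available. For a special type we have $n_T\le1$. Its candidates are unspoiled, so they share no ordinary vertex with any other pool arc. At most $r^2$ of them meet a vertex that was set aside, and any other candidate will do.

Each component formed by the added arcs is a single arc, or a path of two arcs through a special vertex. So $F_{t,j}$ is a forest. The forests consist of distinct unspoiled arcs, so they are pair disjoint. It remains to verify three properties.

\medskip\noindent\emph{A connected splitting.} The forest $F=F_{t,j}$ has exactly $N^{t,j}_T$ arcs of every crossing type $T$. Since $N^{t,j}$ is a pattern, $F$ covers all special slots. Let $A'_i\subseteq A_i$ and $B'_i\subseteq B_i$ be the sets of free slots. Both have size $N^{t,j}_T-|F\cap T|$ for $T=A_i\times B_i$, and we show below that they are non--empty.

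Every edge of kind (a) in the graph of the pattern is also an edge in the graph of the splitting, because of the isolated vertices that were set aside. An edge $ii'$ with $i\ne i'$ of kind (b) or (c) gives a path of $F$ from an ordinary vertex $u$ to an ordinary vertex $v$, with $u^+\in A_i$ and $v^-\in B_{i'}$. This path joins the clusters of $u^-$ and $v^+$. These are joined to $i$ and $i'$ respectively by the classes of $u$ and $v$. As the pattern is good, the splitting is connected.

\medskip\noindent\emph{Kernels.} We added at most $3\delta n$ arcs. Together with (Q1) and (R2), this shows that the set of free slots and the set of marked slots differ in at most $12\delta n$ elements. Fix $i$. For $u\in A_i$ put $a_u=1/(\rho d_u)$ if $u$ is free, and $a_u=0$ otherwise. Define $b_v$ for $v\in B_i$ in the same way. For each fixed $g$ on $B_i$ as in (R3), w.v.h.p.
\begin{equation}\label{eqTest}
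\Big|\sum_v(b_v-1)g(v)\Big|\le3\delta\Lambda^2+\frac{12\delta\Lambda^2}{\rho\alpha}\le\sqrt\delta ,
\end{equation}
and the same holds on $A_i$. Write $Y=Y_i$. We apply \eqref{eqTest} to the $O(n^2)$ functions
$$g(v)=\frac1n,\qquad g(v)=\frac{d_v}n,\qquad g(v)=\frac{x(uv)}{d_u},\qquad g(v)=nY_{uv}Y_{u'v}\qquad(u,u'\in A_i),$$
and to their counterparts on $A_i$. Let $Z_i$ be the matrix on $A'_i\times B'_i$ with entries
$$Z_i(u,v)=\sqrt{a_ub_v}\,Y_{uv}=\frac{x(uv)}{\rho d_ud_v}\le\frac{x(uv)}{\rho\alpha^2}\le\frac{\Lambda x(uv)}\rho .$$
We have $\alpha n/(6L)\le\sum_{v\in B_i}d_v\le n$. So the second function shows that the order $m$ of $Z_i$ lies between $\rho n/\Lambda$ and $2\rho n$. Hence the entries are at most $2L/(\alpha^2m)\le\Lambda/m$. The third function and its counterpart show that all line sums are $1\pm\sqrt\delta$. The first and fourth allow us to apply Lemma \ref{lemSample}, which with \eqref{eqGap} gives $\sigma_2(Z_i)\le1-1/\Lambda$. So $F$ is completable.

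\medskip\noindent\emph{Simultaneously free slots.} Fix an ordinary out--slot $u$, an ordinary in--slot $v$, and $j\in[s]$. If both slots are free in $F_{t,j}$, then both are marked, or one is not covered by $M_{t,j}$, or one lies on a spoiled arc of $M_{t,j}$. By (Q1), the last case occurs for at most four values of $t$. For all but three values of $t$, the two slots lie in distinct blocks of step $t$. Then the first two cases have probability at most $\rho^2+4\delta$, independently for different $t$. By Chernoff's bound, w.v.h.p.\ the slots are simultaneously free for at most $2\rho^2\ell$ values of $t$. Summing over $j$ gives $2\rho^2K$.

\medskip
Let $\mathcal F$ consist of the forests $F_{t,j}$ with $(t,j)$ admissible if (Q1)--(Q4) and all the above events of very high probability hold. Otherwise let $\mathcal F=\emptyset$. Then $\E|\mathcal F|\ge(1-O(\eps))K$, which proves Lemma \ref{lemma1}. \qed

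\subsection{Proof of Lemma \ref{lemma2}}

In the next two lemmas $\Lambda$ denotes any sufficiently large number. The rows and columns of a kernel are identified by an arbitrary bijection, so that it becomes a weighted digraph.

\begin{lemma}\label{lemDense}
Let $Z$ be a $(\Lambda,\Lambda^{-4})$--kernel of order $m\ge\Lambda^{60}$. Then the digraph $D$ of off--diagonal entries of size at least $\Lambda^{-4}/m$ is Hamiltonian.
\end{lemma}

\begin{proof}
We apply Theorem \ref{thmLP} with $\gamma=1/(2\Lambda)$, $\mu=\gamma/16$ and $\nu=\Lambda^{-4}$. In every line, the entries outside $D$ sum to at most $\nu+\Lambda/m\le2\nu$. So all in-- and out--degrees are at least $\gamma m$.

Suppose that a set $X$ with $\mu m\le|X|\le(1-\mu)m$ violates robust expansion. Then some set $X'$ of size $|X|$ contains all but at most $\nu m$ of the vertices with at least $\nu m$ in--neighbours in $X$. Writing bars for complements, we get
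$$Z(X,\overline{X'})\le2\nu m+m(\nu\Lambda+2\nu)\le2m/\Lambda^3 .$$
On the other hand, the line sums and Ky Fan's inequality give
$$2\Big(1-\nu-\frac{Z(X,\overline{X'})}{\mu m}\Big)\le\frac{Z(X,X')}{|X|}+\frac{Z(\overline X,\overline{X'})}{m-|X|}\le\sigma_1(Z)+\sigma_2(Z)\le2+\nu-\frac1\Lambda .$$
So $Z(X,\overline{X'})\ge m/(128\Lambda^2)$, a contradiction.
\end{proof}

\begin{lemma}\label{lemSparse}
Let $Z$ be a $(\Lambda,\Lambda^{-5})$--kernel of order $m$, where $\Lambda^{200}\le m\le e^\Lambda$. Then $\Gamma(\Lambda^{70}Z)$ is Hamiltonian with probability at least $1-2^{-\Lambda}$.
\end{lemma}

\begin{proof}
Let $b=\lceil\Lambda^{61}\rceil$, and write $m=qb+t$ with $0\le t<b\le q$. Order the vertices uniformly at random, and cut the order into intervals $U_1,\dots,U_q$. The first $t$ intervals have size $b+1$ and the others have size $b$. Consider the pairs $(U_i,U_{i+1})$ for $i<q$, and the closing pair $(U_q,U_1)$. If $t>0$, let $v$ be the last vertex of $U_t$, and use $(U_t\setminus\{v\},U_{t+1})$ and $(U_q\cup\{v\},U_1)$ in place of the two unbalanced pairs.

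Each pair $(U,U')$ now consists of two sets of a common size $b'\in\{b,b+1\}$, each uniformly distributed. Apply Hoeffding's inequality, with deviation $\Lambda^{-5}$, to the averages over $U'$ of the functions $mZ_{u\cdot}$ and $m^2Z_{u\cdot}Z_{u'\cdot}$. Do the same for columns and $U$. With probability at least $1/2$ all these estimates hold for all pairs. Then Lemma \ref{lemSample}, with weights $m/b'$ on $U$ and $U'$, shows that each matrix $\frac m{b'}Z[U,U']$ is a $(2\Lambda,(2\Lambda)^{-4})$--kernel. Condition on this event.

Lemma \ref{lemDense} gives a perfect matching in each pair other than the closing one. These matchings form paths that cover all the vertices. Apply Lemma \ref{lemDense} to the closing pair, with its two sets identified along these paths. We obtain a random Hamilton cycle $H'$, all of whose arcs have $Z$--weight at least $(2\Lambda)^{-4}/m$.

We claim that $H'$ is $(120b/m)$--spread. Given the position of the tail of an arc of $H'$, there are at most $2b+2$ possible positions for its head. Let $J$ be a union of $a$ disjoint non--trivial paths, with $k\ge a$ arcs in total. Then
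$$\Pr(J\subseteq H')\le2\cdot\frac{m^a(2b+2)^k(m-a-k)!}{m!}\le2m^a(2b+2)^k\Big(\frac em\Big)^{a+k}\le2\Big(\frac{30b}m\Big)^k .$$
If $J$ is a whole Hamilton cycle, apply this to $J$ minus one arc and use $m\le2^m$. The claim follows.

In $\Gamma(\Lambda^{68}Z)$, each arc that $H'$ may use is present with probability at least $\Lambda^{63}/m$. This exceeds $C_0(120b/m)\log m$. By Theorem \ref{thmFKNP}, this digraph is Hamiltonian with probability at least $1/2$. Finally, $\Gamma(\Lambda^{70}Z)$ contains $\lceil\Lambda\rceil$ independent copies of it.
\end{proof}

We now prove Lemma \ref{lemma2}, with $\Lambda=L^4$ again. In each kernel $Z_i$ of $F$, replace the entries lying on edges of $Q$ by zeros, and call the result $Z'_i$. If $Z_i$ has order $m\ge\rho n/\Lambda$, then the line sums and $\sigma_2$ change by at most $2K\Lambda/m\le\Lambda^{-6}$. So $Z'_i$ is a $(2\Lambda,(2\Lambda)^{-5})$--kernel, and $(2\Lambda)^{200}\le m\le n\le e^{2\Lambda}$. Moreover,
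$$(2\Lambda)^{70}Z'_i\le(2\Lambda)^{71}x/\rho\le\eps x/(2\rho^2).$$
Hence $\Gamma(y)$ contains independent copies $D_i$ of the digraphs $\Gamma((2\Lambda)^{70}Z'_i)$. By Lemmas \ref{lemSparse} and \ref{lemMerge}, they extend $F$ to a Hamilton cycle with probability at least $1-4L\cdot2^{-2\Lambda}\ge1-\eps$. \qed

\section{Sparse packings}\label{sec-ex}

Here we prove Theorem \ref{thmExample}. Let $m$ be large, $b=10m^2$ and $t=\lceil3\log_2m\rceil$. The vertex set of $G$ consists of the following \emph{pieces}.
\begin{itemize}
\item A main piece $X_1\cup\dots\cup X_5$, where the five sets have sizes $b+m-1,\ b,\ b+1,\ b,\ b$. It contains all arcs from $X_i$ to $X_{i+1}$, with indices modulo 5.
\item For $0\le j\le t$ and $a\in[m]$, a piece $C_{j,a}=P_{j,a}\cup Q_{j,a}$, where both sets have size $b$. It contains all arcs between the two sets, in both directions.
\end{itemize}
The slots are partitioned into the clusters $M_i=X_i^+\cup X_{i+1}^-$, $E_{j,a}=P_{j,a}^+\cup Q_{j,a}^-$ and $D_{j,a}=Q_{j,a}^+\cup P_{j,a}^-$. A \emph{wire} from one cluster to another consists of all arcs from the out--slots of the first to the in--slots of the second. A \emph{thin wire} is a single such arc. For all $a,a'\in[m]$ we add:
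\begin{itemize}
\item the \emph{even lane} $a$, a path of wires $M_1\to E_{0,a}\to E_{2,a}\to\dots\to M_4$ through all even $j$;
\item the \emph{odd lane} $a$, a path of wires $M_4\to E_{1,a}\to E_{3,a}\to\dots\to M_5$ through all odd $j$;
\item wires $M_3\to D_{0,a}$ and $D_{t,a}\to M_2$, and thin wires $D_{j-1,a}\to D_{j,a'}$ for $1\le j\le t$.
\end{itemize}
We have $n=\Theta(m^3\log m)$, so the following two lemmas prove the theorem.

\begin{lemma}
The digraph $G_{1/2}$ is Hamiltonian with probability at most $1/m$.
\end{lemma}

\begin{proof}
A Hamilton cycle covers each slot once. So its numbers of arcs on the wires form an integer flow, in which the net outflow of a cluster is its number of out--slots minus its number of in--slots. This difference is $m-1$ at $M_1$, $-(m-1)$ at $M_5$, $1$ at $M_3$, $-1$ at $M_2$, and $0$ elsewhere.

Thus the $m$ even lanes carry $m-1$ units in total, and some even lane $a$ is unused. Likewise some odd lane $a'$ is unused. The flow from $M_3$ to $M_2$ is a single path, which visits one cluster $D_{j,\cdot}$ for each $j$. The cycle has to enter every piece. So this path visits $D_{j,a}$ for all even $j$, and $D_{j,a'}$ for all odd $j$. Hence the cycle uses $t$ thin wires determined by $(a,a')$. The probability that they all survive for some $(a,a')$ is at most $m^22^{-t}\le1/m$.
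\end{proof}

\begin{lemma}
$h(G)\ge m^2$.
\end{lemma}

\begin{proof}
We construct one cycle for each pair $(a,a')$ in turn. Take the path from $M_3$ to $M_2$ described above, all even lanes except $a$, and all odd lanes except $a'$. Choose one arc on each of their wires, so that the chosen arcs are vertex disjoint and not used by earlier cycles. This is possible, since the thin wires involved are vertex disjoint and belong to no other pair $(a,a')$, and the remaining arcs can be chosen greedily.

The chosen arcs form a forest. Every cluster has equally many free out--slots and in--slots, and at least $b-2m$ of each. This splitting is connected: isolated vertices join the clusters within each piece, and the chosen arcs connect every piece to the main one.

Earlier cycles have used fewer than $m^2$ arcs at each slot. So under any identification, the unused arcs between the free slots of a cluster form a digraph whose in-- and out--degrees are at least half its order. Such a digraph is Hamiltonian by the theorem of Ghouila-Houri \cite{GH}. Lemma \ref{lemMerge}, with $\kappa=0$, completes the cycle.
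\end{proof}

\section{Concluding remarks}\label{sec-rem}

The constant $c$ given by our proof is very small, and we have not tried to optimize it. It would be interesting to find the least $\gamma$ such that $h(G)\ge n^{\gamma+a}$, for any fixed $a>0$, forces $h(G_{1/2})=(\frac12+o(1))h(G)$ with high probability. For digraphs, Theorems \ref{thmMain} and \ref{thmExample} give $2/3\le\gamma<1$.

For base graphs with $h(G)=\Omega(n)$, Corollary \ref{corHit} applies once $k$ exceeds a fixed power of $\log n$. Some such condition is needed, since already for $K_n$ the conclusion fails when $k=O(\log n)$. We do not know whether $k/\log n\to\infty$ always suffices.

Finally, Corollary \ref{corHit} determines the hitting time only up to a factor of $1+o(1)$. It therefore does not recover the exact equalities of hitting times proved in \cite{AK,CCIW} for particular base graphs and small $k$.

\end{document}
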